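# Global minimality of magnetic Ginzburg–Landau vortices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the degree-one vortex is the unique minimizer of the planar magnetic Ginzburg–Landau energy in its degree class, for every coupling constant $\lambda>0$. For $0<\lambda<1$ we prove the same for the symmetric vortex of every degree. Hence a symmetric vortex is a global minimizer exactly when it is linearly stable, and the corresponding straight vortex sheets minimize energy in every dimension.

## 1. Introduction

For $\psi\in H^1_{\rm loc}(\mathbb R^2;\mathbb C)$ and $A\in H^1_{\rm loc}(\mathbb R^2;\mathbb R^2)$, write
$$D=\nabla-iA,\qquad B=\operatorname{curl}A,\qquad j=\langle i\psi,D\psi\rangle,$$
where $\langle z,z'\rangle=\operatorname{Re}(z\overline{z'})$. The energy is
$$E(\psi,A)=\int_{\mathbb R^2}|D\psi|^2+B^2+V(|\psi|),\qquad V(s)=\frac\lambda4(1-s^2)^2 .$$
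A *configuration* is a pair of finite energy. Its *degree* is the integer
$$\frac1{2\pi}\int_{\mathbb R^2}\mu,\qquad \mu=2\langle iD_1\psi,D_2\psi\rangle+(1-|\psi|^2)B=\operatorname{curl}(j+A).$$
The Euler–Lagrange equations are
$$-(D_1^2+D_2^2)\psi=\frac\lambda2(1-|\psi|^2)\psi,\qquad j=(\partial_2B,-\partial_1B).\tag{1.1}$$

For each $N\ge1$ there is a symmetric solution, the *$N$-vortex* [Pl, BC]:
$$\psi=f(r)e^{iN\theta},\qquad A=(N-\gamma(r))\,d\theta .$$
It minimizes $E$ among pairs of this form, and we call its energy $e_N$. The $(-N)$-vortex is $(\bar\psi,-A)$. Two configurations are *equivalent* if they differ by a translation and a gauge transformation.

### Previous results

Jaffe and Taubes [JT] conjectured that all the vortices are stable for $\lambda<1$, and that only those of degree $\pm1$ are stable for $\lambda>1$. The global form of their problem asks whether these vortices minimize $E$ in their degree classes, and whether all minimizers are symmetric. The following is known.

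* For $\lambda=1$ the minimum is $2\pi|N|$, and the minimizers are classified by their zeros (Bogomolny [Bo], Taubes [Ta]).
* Gustafson and Sigal [GS] proved the *linear* stability conjecture. Wang, Wei and Ye [WWY] recently computed the index of the unstable $2$-vortex.
* For *sufficiently large* $\lambda$, the $1$-vortex is the unique minimizer (Rivière [Ri]; see also Pacard–Rivière [PR]).
* Murakami [Mu] recently proved uniqueness *among symmetric solutions* for all $N$ and $\lambda$.

Without the magnetic field, the degree-one problem in the plane was solved by Mironescu [Mi]. See [CLWY, IN, LZ] for recent advances in that setting.

### New results

**Theorem 1.**

**(a)** *Let $\lambda>0$. Every configuration of nonzero degree satisfies $E\ge e_1$. Equality holds only if it is equivalent to the vortex of degree $1$ or $-1$.*

**(b)** *Let $0<\lambda<1$ and $N\neq0$. Every configuration of degree $N$ satisfies $E\ge e_{|N|}$. Equality holds only if it is equivalent to the $N$-vortex. Moreover, $e_n/n$ is strictly decreasing in $n\ge 1$.*

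No assumption is made on the symmetry or the zeros of the competitors. The range is sharp: for $|N|\ge2$, uniqueness fails at $\lambda=1$ by [Ta], and minimality fails for $\lambda>1$ by [GS].

**Corollary 2.** *Suppose $|N|=1$ or $\lambda\le1$. For every $n\ge3$, the $N$-vortex extended trivially to $\mathbb R^2\times\mathbb R^{n-2}$ minimizes $\int|D\psi|^2+|dA|^2+V$ under compactly supported perturbations.*

Liu, Ma, Wei and Wu [LMWW] constructed solutions in $\mathbb R^4$ modeled on the degree-one sheet, and conjectured that they minimize energy. This presupposes the minimality of the sheet itself, which Corollary 2 establishes for all $\lambda$.

We do not settle their conjecture for the curved solutions. Nor do we prove the remaining part of the Jaffe–Taubes picture, that no minimizer of degree $|N|\ge2$ exists for any $\lambda>1$.

### Method

For $\lambda<1$ we symmetrize along the level sets of $|\psi|$. Symmetrization can increase the energy of the current, so we keep the isoperimetric defect as a weight in a one-dimensional problem. The minimum of that problem turns out to increase with the weight.

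For $\lambda>1$ we divide a competitor by the vortex, as in [LM, Mi]. We add to the energy difference a Pohozaev identity with weight $(h-\frac12)_+/\gamma$, where $h$ is the magnetic field of the vortex. This cancels the indefinite vorticity term in the core. The remaining magnetic terms are controlled by an a priori bound on $B$ and a nonlinear Hardy inequality.

## 2. Reduction to solutions

We use the following standard facts about finite-energy weak solutions of (1.1); see [JT].

* In Coulomb gauge they are real analytic.
* Either $E=0$, or $|\psi|<1$ everywhere.
* The quantities $1-|\psi|^2$, $|D\psi|$ and $B$ decay exponentially.
* The degree equals both $\frac1{2\pi}\int B$ and the winding number of $\psi$ at infinity.
* The virial identity $\int B^2=\int V$ holds.

From now on, a *solution* is a smooth finite-energy solution. If $\Omega$ is a bounded smooth open set and $\psi\ne0$ on $\partial\Omega$, Stokes' theorem gives
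$$\oint_{\partial\Omega}\frac{j\cdot \mathbf t}{|\psi|^2}+\int_\Omega B=2\pi\operatorname{wind}(\psi,\partial\Omega),\tag{2.1}$$
where $\mathbf t$ is the positively oriented unit tangent.

**Lemma 3.** *Let $N\neq0$, and let $m_N$ be the infimum of $E$ in degree $N$. There are finitely many solutions, with nonzero degrees adding up to $N$, whose energies add up to at most $m_N$.*

*Proof.* Take a configuration of degree $N$ and a small $\delta>0$. Choose $R\ge1$ so that the energy in $\{r>R\}$ is less than $\delta$. Approximate the configuration in $H^1(\{r<R+1\})$ by a smooth pair. Then choose a circle $r=\varrho\in(R,R+1)$ on which the integral of the energy density is less than $2\delta$.

On this circle $u=|\psi|$ is uniformly close to $1$. After a gauge change we may write there $\psi=ue^{i\varphi}$ and $A=(\varphi'-q)d\theta$. For $r>\varrho$, replace the pair by
$$\psi=(1+\chi(u-1))e^{i\varphi},\qquad A=(\varphi'-\chi q)\,d\theta,\qquad\chi=(1+\varrho-r)_+ .$$
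This changes $E$ and $\int\mu$ by $O(\delta)$, so the new pair has winding number $N$. Outside a disc it is gauge equivalent to $(1,0)$. It therefore defines a pair with the same energy on the line bundle of degree $N$ over any sufficiently large flat square torus.

On each such torus the energy has a smooth minimizer, by the direct method in Coulomb gauge. It satisfies $|\psi|\le1$ by the maximum principle. We obtain solutions on tori whose sides tend to infinity, with $\limsup E\le m_N$.

Interior estimates in local Coulomb gauges bound $B$, $\psi$ and all their covariant derivatives uniformly. Hence every unit disc centered in $\{|\psi|\le\frac12\}$ carries a fixed positive amount of energy. After passing to a subsequence, this set is covered by a fixed number of discs of fixed radius, whose mutual distances tend to infinity. The winding numbers on their boundaries add up to $N$.

Center at each disc, use the radial gauge, and pass to a limit in $C^\infty_{\rm loc}$. The limits are solutions on $\mathbb R^2$, and their degrees are these winding numbers. By Fatou's lemma their total energy is at most $m_N$. Discard those of degree zero. ∎

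## 3. A weighted radial problem

Throughout, $r=e^t$ and a dot denotes $d/dt$. Fix $N\ge1$. Let $\mathcal X_N$ be the set of pairs $(f,\gamma)\in H^1_{\rm loc}(\mathbb R)^2$ with $0\le f\le1$ and $\gamma(-\infty)=N$. For a measurable weight $w\ge1$, put
$$I_w(f,\gamma)=\int_{\mathbb R}\Big(w\dot f^2+\frac{f^2\gamma^2}{w}+\frac{\dot\gamma^2}{r^2}+r^2V(f)\Big)dt,\qquad i_N(w)=\inf_{\mathcal X_N}I_w .$$
The energy of the symmetric pair with profile $(f,\gamma)$ is $2\pi I_1(f,\gamma)$. Thus $e_N=2\pi i_N(1)$.

**Lemma 4.** *If $w$ is bounded, then $i_N(w)$ is attained. If also $\lambda\ne1$, every minimizer satisfies*
$$(1-\lambda)(w\dot f-f\gamma)>0\quad\text{a.e.}$$

For $w=1$ this inequality appears in [GS].

*Proof.* Replacing $f$ by $\min(|f|,1)$, and truncating $\gamma$ to $[0,N]$, does not increase $I_w$. Also $|\gamma(t)-N|^2\le r^2I_w/2$. So the direct method gives a minimizer, and every minimizer solves the unconstrained Euler–Lagrange equations. Strict convexity in $\gamma$ shows that $0\le\gamma\le N$.

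With $P=w\dot f$ and $h=-\dot\gamma/r^2$, the equations are
$$\dot P=\frac{f\gamma^2}{w}-\frac\lambda2r^2f(1-f^2),\qquad \dot h=-\frac{f^2\gamma}{w}.\tag{3.1}$$
At a zero of $f\ge0$ we would have $P=0$. Uniqueness for linear ODEs would give $f\equiv0$, which has infinite energy. So $f>0$, and in the same way $\gamma>0$.

Put $z=P-f\gamma$ and $\zeta=h-\frac\lambda2(1-f^2)$. Then $z$ and $r\zeta$ belong to $L^2(\mathbb R)$, and
$$\dot z+\frac\gamma wz=r^2f\zeta,\qquad\dot\zeta=\frac fw\big(\lambda z+(\lambda-1)f\gamma\big).\tag{3.2}$$
Let $s=\operatorname{sign}(\lambda-1)$, and suppose that $sz(t_0)>0$. The function $Z=sz\exp\int_{t_0}^t\gamma/w$ tends to zero along a sequence $t\to-\infty$. Hence $Z>0$ and $s\zeta>0$ at some $t_1<t_0$. By (3.2), both functions increase from $t_1$ on. This contradicts $r\zeta\in L^2$. Thus $sz\le0$.

Almost everywhere on $\{z=0\}$ we have $\dot z=0$, hence $\zeta=0$, hence $\dot\zeta=0$. By (3.2) this set is null. ∎

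**Lemma 5.** *Let $\lambda<1$, and let $1\le w_0\le w_1$ be bounded. Then $i_N(w_0)\le i_N(w_1)$, with equality only if $w_0=w_1$ a.e.*

*Proof.* Put $\varrho=w_1/w_0$, $w_\tau=w_0\varrho^\tau$ and $i(\tau)=i_N(w_\tau)$. For a minimizer at $\tau$, Lemma 4 gives
$$K_1:=w_\tau\dot f^2>K_2:=f^2\gamma^2/w_\tau\quad\text{a.e.}$$
Using this minimizer as a competitor at $\tau-\delta$, we get
$$\begin{aligned}i(\tau-\delta)&\le i(\tau)+\int(\varrho^{-\delta}-1)K_1+(\varrho^\delta-1)K_2\\&\le(1+C\delta^2)\,i(\tau)-\delta\int(K_1-K_2)\log\varrho ,\end{aligned}$$
where $C$ depends only on $\sup\varrho$. Iterating over finer and finer partitions shows that $i$ is nondecreasing. If $\varrho\not\equiv1$, the same inequality gives $i(1-\delta)<i(1)$ for small $\delta$. ∎

**Lemma 6.** *The minimizer of $I_1$ in $\mathcal X_N$ is unique, and $e_N$ is strictly increasing in $N$. If $\lambda<1$, then $e_N/N$ is strictly decreasing.*

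*Proof.* Uniqueness is contained in [Mu]. For minimizers, the lattice argument used there is short. Variation by translations in $t$ gives $\int\dot\gamma^2/r^2=\int r^2V$. Multiplying the first equation of (3.1) by $f$ and integrating then gives
$$i_N(1)=\frac\lambda2\int r^2(1-f^2)\,dt .$$
Given two minimizers, the pairs $(\max f_i,\min\gamma_i)$ and $(\min f_i,\max\gamma_i)$ have no greater total energy. So both are minimizers. The formula forces $f_1=f_2$, and strict convexity gives $\gamma_1=\gamma_2$.

Let $n<N$. Multiplying the profile $\gamma$ of the $N$-vortex by $n/N$ shows that $e_n<e_N$.

Now let $(f,\gamma)$ be the profile of the $n$-vortex, and write $N/n=k=e^{2c}$. The pair $(f(t-c),k\gamma(t-c))$ lies in $\mathcal X_N$, and $I_k$ takes the value $k\,i_n(1)$ on it. For $\lambda<1$, Lemma 5 gives $i_N(1)<i_N(k)\le k\,i_n(1)$. ∎

We also use the standard properties of the vortex [Pl, BC, GS]. It is a smooth solution with
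$$0<f<1,\qquad\dot f>0,\qquad0<\gamma<N,\qquad h>0,$$
and $f=cr^N+O(r^{N+2})$ at the origin, with $c>0$.

## 4. The case $\lambda<1$

**Proposition 7.** *Let $\lambda<1$. A solution of degree $N\ge1$ has $E\ge e_N$, with equality only if it is equivalent to the $N$-vortex.*

*Proof.* Let $u=|\psi|$ and $Q=j/u^2$, so that $|D\psi|^2=|\nabla u|^2+u^2|Q|^2$ where $u>0$. The function $u^2$ is analytic and proper as a map onto $[0,1)$. Its level sets are therefore null, and it has finitely many critical values in each $[0,\tau]$ with $\tau<1$.

Define $F(t)\in(0,1)$ and $\Gamma(t)$ by
$$\Omega_t=\{u<F(t)\},\qquad|\Omega_t|=\pi r^2,\qquad\Gamma(t)=N-\frac1{2\pi}\int_{\Omega_t}B .$$
The function $F$ is continuous, increasing, and smooth off a discrete set. Since $u$ is Lipschitz and has a zero, $F\le Cr$. The function $\Gamma$ is bounded and locally Lipschitz, and $\Gamma(-\infty)=N$.

**The inequality.** On a regular level set, put
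$$w(t)=\frac1{4\pi^2r^2}\oint_{\partial\Omega_t}|\nabla u|\ \oint_{\partial\Omega_t}\frac1{|\nabla u|}\ \ge\ \frac{|\partial\Omega_t|^2}{4\pi|\Omega_t|}\ \ge\ 1 .\tag{4.1}$$
The coarea formula and (2.1) give
$$\oint\frac1{|\nabla u|}=\frac{2\pi r^2}{\dot F},\quad\oint|\nabla u|=2\pi w\dot F,\quad\oint Q\cdot\mathbf t=2\pi\Gamma,\quad\oint\frac B{|\nabla u|}=-\frac{2\pi\dot\Gamma}{\dot F}.$$
By Cauchy–Schwarz,
$$\dot F\oint\frac{|Q|^2}{|\nabla u|}\ge\frac{2\pi\Gamma^2}{w},\qquad\dot F\oint\frac{B^2}{|\nabla u|}\ge\frac{2\pi\dot\Gamma^2}{r^2}.\tag{4.2}$$
Integrating over the levels yields $E\ge2\pi I_w(F,\Gamma)$. In particular, $(F,\Gamma)\in\mathcal X_N$.

The weight $w$ may be unbounded. Let $\Gamma_R=\chi(t-R)\Gamma$, where $\chi$ decreases smoothly from $1$ to $0$ on $[0,1]$. For $K\ge2$, Lemma 5 gives
$$i_N(\min(w,2))\le I_{\min(w,K)}(F,\Gamma_R)\le I_w(F,\Gamma_R)+\frac1K\int F^2\Gamma_R^2\,dt .$$
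The last integral is finite. Let $K\to\infty$, and then let $R\to\infty$, using that $\Gamma$ is bounded. We obtain
$$E\ge2\pi I_w(F,\Gamma)\ge2\pi\, i_N(\min(w,2))\ge e_N .$$

**The equality case.** If $E=e_N$, then $w=1$ a.e. by Lemma 5. By Lemma 6, $(F,\Gamma)$ is the vortex profile $(f,\gamma)$.

Regard $f$ as a function of $r$, and write $u(x)=f(\rho(x))$. Equality in (4.1) shows that, for almost every $r$, the set $\{\rho<r\}$ is a disc of radius $r$ and $|\nabla\rho|=1$ on its boundary. By continuity, $|\nabla\rho|=1$ on $\{\rho>0\}$, so $\rho$ is $1$-Lipschitz.

For $r<r'$, the $(r'-r)$-neighborhood of the smaller disc therefore lies in the larger one. So the discs are concentric, and we put their center at the origin.

Equality in (4.2) now gives $Q=\gamma\,d\theta$ and $B=h$. After a gauge change, $A$ is the connection of the vortex. Then $\psi/(fe^{iN\theta})$ has modulus one and zero gradient on $\mathbb R^2\setminus\{0\}$, so it is constant. ∎

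## 5. The case $\lambda>1$

**Proposition 8.** *Let $\lambda>1$. A solution of degree $N\ge1$ with $E\le e_1$ is equivalent to the $1$-vortex.*

In this section $(\psi_0,A_0)=(fe^{i\theta},(1-\gamma)d\theta)$ is the $1$-vortex, and $h$ is its magnetic field. Put
$$p=f^2,\quad g=1-p,\quad a=1-\gamma,\quad\sigma=\frac{\dot f}f,\quad\nu=\frac{r^2h}\gamma,\quad y=h-\frac12,\quad k=h-\frac g2=y+\frac p2 .$$
Equations (3.1) become
$$\dot\gamma=-r^2h=-\nu\gamma,\qquad\dot h=-p\gamma,\qquad\dot p=2\sigma p,\qquad\dot\sigma=\gamma^2-\sigma^2-\frac\lambda2r^2g .\tag{5.1}$$
As $t\to-\infty$, both $\sigma$ and $\gamma$ tend to $1$.

### 5.1 Inequalities for the profile

**Lemma 9.** *The following hold for all $r>0$.*

1. *$0<\sigma\le\gamma$, $\ k>0$, and $r^2h\le2a$. Moreover, $y$ decreases and changes sign at a unique point $t_*$.*
2. *$h\le\lambda/2$ and $1-\sigma\le\lambda a$.*
3. *$r^2h^2\le p\gamma^2$.*
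4. *$\sigma\ge\gamma g$.*

*Proof.* (1) Lemma 4 gives $\sigma<\gamma$ a.e. Since $\dot k=-p(\gamma-\sigma)$, the function $k$ decreases strictly to $0$. Thus $k>0$, and $h>\frac12$ at the origin. Since $h$ decreases to $0$, the point $t_*$ exists, and $a=\int_{-\infty}^tr^2h\,dt\ge r^2h/2$.

(2) The function $\gamma-\sigma\ge0$ vanishes at $-\infty$. By (1),
$$\frac d{dt}(\gamma-\sigma)\le r^2\Big(\frac{\lambda g}2-h\Big)\le(\lambda-1)r^2h=(\lambda-1)\dot a .$$
The first inequality forces $h\le\lambda/2$ at the origin, and hence everywhere. Integration gives $\gamma-\sigma\le(\lambda-1)a$, which is the second claim.

(3) The function $Z=rh/(f\gamma)$ satisfies
$$\frac{dZ}{dr}=\frac{(1-\sigma)Z}r+f(Z^2-1).$$
If $Z>1$ somewhere, then $Z$ blows up at a finite radius. This is impossible.

(4) Let $q=\sigma/g$ and $U=q/\gamma$. Then $U(-\infty)=1$, and
$$\dot q=\frac{\gamma^2}g+(3p-1)q^2-\frac\lambda2r^2,\qquad\dot\nu=2\nu+\nu^2-r^2p .$$
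At a critical point of $U$ we have $\dot q=-\nu q$, and so
$$\begin{aligned}\gamma\ddot U&=\ddot q-2\dot q-r^2pq\\&=-2\nu\Big[\frac{\gamma^2}g+(3p-1)q^2\Big]-\frac{2\gamma^2}g(1-qp)+2q^2(1-3p+3qgp)-r^2pq .\end{aligned}$$
Suppose that $U\le1$ there, so that $q\le\gamma<1$. The bracket is positive, the second term is at most $-2\gamma^2$, and the third is at most $2q^2$. Hence $\ddot U<0$.

Consequently, if $U<1$ somewhere, then $U<1$ for all large $t$. For such $t$ we get $-\dot g/g\le2p\gamma=-2\dot h$, which is integrable. This contradicts $g\to0$. ∎

### 5.2 A bound on the magnetic field

Define
$$d=\begin{cases}(\sqrt\lambda-0.4)/3,&1<\lambda\le4,\\0.03+\sqrt\lambda/4,&4<\lambda\le16,\\1.03+\frac12\log(\lambda/16),&\lambda>16,\end{cases}\qquad\qquad b=\frac12+d .$$

**Lemma 10.** *Every solution of nonzero degree with $E\le e_1$ satisfies $|B|\le b$. In particular, $h\le b$ and $y\le d$.*

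*Proof.* Write $u=|\psi|$ and $G=1-u^2$. Put $\zeta=|\nabla u|$ and $\xi=|j|/u$, so that $|D\psi|^2=\zeta^2+\xi^2$ a.e.

*Step 1.* Let $s\in(0,\sup B)$ be a regular value of $B$. By (1.1), on the boundary of $\{B>s\}$ we have $j\cdot\mathbf t=|\nabla B|>0$. In particular $\psi\neq0$ there. The winding number in (2.1) is then a positive integer, so
$$\oint_{B=s}\frac{|\nabla B|}{u^2}+\int_{B>s}B\ge2\pi .$$
Integrate in $s$, and argue in the same way for $-B$. This gives
$$2\pi\sup|B|\le\int(\xi^2+B^2)=E-\int(\zeta^2+V).\tag{5.2}$$

*Step 2.* We have $\mu+\operatorname{curl}(Gj)=4G\langle iD_1\psi,D_2\psi\rangle+G^2B$. Since the degree is nonzero,
$$2\pi\le\int4G\zeta\xi+G^2|B| .$$
Testing (1.1) with $G\psi$ gives
$$\int G\xi^2+(3G-2)\zeta^2=2\int(1-G)V .$$
Let $c=\sqrt{0.14}>0.374$. Since $0\le G\le1$ and $\lambda\ge1$,
$$4cG\zeta\xi\le\tfrac25G\xi^2+\tfrac75G\zeta^2\le\tfrac25\big(G\xi^2+(3G-2)\zeta^2\big)+\zeta^2,$$
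$$cG^2|B|\le\tfrac15B^2+\tfrac45GV .$$
Together with $\int B^2=\int V$, these relations yield $2\pi c\le\int(\zeta^2+V)$. By (5.2),
$$\sup|B|\le\frac{e_1}{2\pi}-0.374 .\tag{5.3}$$

*Step 3.* Let $0<q<1$ and $s=r^2/R^2$. Use the trial profile with squared modulus $s/(s+q)$, as in [Cl], and with $1/(1+s)$ in place of $\gamma$. The four terms of $I_1$ are $\frac14$, $\phi(q)$, $\frac2{3R^2}$ and $\frac{\lambda qR^2}8$, where
$$\phi(q)=\frac12\int_0^\infty\frac{ds}{(s+q)(1+s)^2}=\frac12\Big(\frac{\log(1/q)}{(1-q)^2}-\frac1{1-q}\Big).$$
Optimizing in $R$ gives
$$\frac{e_1}{2\pi}\le\frac14+\phi(q)+\sqrt{\lambda q/3}.$$
We have $\phi(\frac13)<0.486$ and $\phi(\frac3{16})<0.653$. The integral formula also shows that $-q\phi'(q)\le\frac12$. In the three ranges of $\lambda$, take $q=\frac13$, $q=\frac3{16}$ and $q=\frac3\lambda$ respectively. Then (5.3) gives $|B|\le b$. ∎

We need one elementary inequality for $d$. Put
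$$\Phi(d)=\begin{cases}d^2\max(1,4d),&d\le11,\\4d^3(1+d),&d>11.\end{cases}$$

**Lemma 11.** *For every $\lambda>1$,*
$$\varepsilon:=1+\frac\lambda2-(1+d)^2-\Phi(d)>0.$$

*Proof.* *Case $\lambda\le4$.* Here $\lambda=(3d+0.4)^2$ and $\frac15<d\le\frac8{15}$. For $d\le\frac14$ we have $\varepsilon=2.5d^2-0.8d+0.08$, which has negative discriminant. For $d\ge\frac14$,
$$\varepsilon=0.08-0.8d+3.5d^2-4d^3 .$$
On $[\frac14,\frac8{15}]$ this cubic first increases and then decreases. It exceeds $0.03$ at both endpoints.

*Case $4<\lambda\le16$.* Here $0.53<d\le1.03$ and
$$\varepsilon=0.0072+d\,(7d-4d^2-2.48).$$
The bracket is concave, and it is positive at $0.53$ and at $1.03$.

*Case $\lambda>16$.* Write $\lambda=16e^{2\tau}$ and $d=1.03+\tau$. If $d\le11$, then
$$\varepsilon\ge(9+16\tau+16\tau^2+10\tau^3)-(8.5+17\tau+14\tau^2+4\tau^3)\ge\tfrac12-\tau+2\tau^2>0 .$$
If $d>11$, then $\tau>9$, and $(1+d)^2+\Phi(d)\le5(\tau+3)^4\le5e^{2\tau}<\lambda/2$. ∎

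### 5.3 An identity for the energy difference

Let $(\psi,A)$ be as in Proposition 8. Its degree is nonzero, so we may translate it to have $\psi(0)=0$. On the cylinder with coordinates $(t,\theta)$, define
$$v=\frac\psi{\psi_0},\qquad\alpha=A-A_0,\qquad\beta=B-h,\qquad\eta=1-|v|^2 .$$
With $\mathcal D=\nabla-i\alpha$ in these coordinates, put
$$X=\mathcal D_\theta v,\qquad Y=\mathcal D_tv,\qquad J=\langle iv,X\rangle,\qquad m=2\langle iY,X\rangle+r^2\beta\eta .$$
We will use
$$|v|^2\le1/p,\qquad\partial_t\eta=-2\langle v,Y\rangle,\qquad[\mathcal D_t,\mathcal D_\theta]=-ir^2\beta .$$

Write $\simeq$ for equality after integration in $\theta$. The commutator formula gives
$$m\simeq\partial_tJ+r^2\beta\simeq\partial_t(J+\alpha_\theta).\tag{5.4}$$

Let $\mathbf e$ and $\mathbf e_0$ be the energy densities of $(\psi,A)$ and $(\psi_0,A_0)$. Then
$$r^2\mathbf e=p|Y+\sigma v|^2+p|X+i\gamma v|^2+r^2(h+\beta)^2+\frac\lambda4r^2(g+p\eta)^2 .$$
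Expand this, using (5.4), $\dot h=-p\gamma$ and $\frac d{dt}(p\sigma)=p(\sigma^2+\gamma^2)-\frac\lambda2r^2pg$. The result is
$$r^2(\mathbf e-\mathbf e_0)\simeq p(|X|^2+|Y|^2)+r^2\beta^2+\frac\lambda4r^2p^2\eta^2+2hm-\partial_t(p\sigma\eta+2hJ).\tag{5.5}$$

The equations for $\psi$ and $\psi_0$ give
$$\mathcal D_tY+\mathcal D_\theta X+2\sigma Y+2i\gamma X+\frac\lambda2r^2p\,\eta v=0 .$$
Taking the scalar product with $2Y$ yields the Pohozaev identity
$$\partial_t(|Y|^2-|X|^2)-\frac\lambda4r^2p\,\partial_t(\eta^2)+4\sigma|Y|^2-2\gamma m-2r^2\beta(J-\gamma\eta)\simeq0 .\tag{5.6}$$

Now choose the Lipschitz weight
$$\omega=\frac{y_+}\gamma .$$
It vanishes for $t\ge t_*$, and $\dot\omega=\nu\omega-p$ for $t<t_*$. Add $\omega$ times (5.6) to (5.5). Write $2hm=m+2ym$, and apply (5.4) to the first summand. We obtain $r^2(\mathbf e-\mathbf e_0)\simeq\mathcal Q+\partial_t\mathcal H$, where
$$\mathcal H=\omega\Big(|Y|^2-|X|^2-\frac\lambda4r^2p\eta^2\Big)-p\sigma\eta-2yJ+\alpha_\theta .$$
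For $t>t_*$,
$$\mathcal Q=p(|X|^2+|Y|^2)+r^2\beta^2+\frac\lambda4r^2p^2\eta^2+2ym .\tag{5.7}$$
For $t<t_*$ the terms containing $m$ cancel, and
$$\mathcal Q=\nu\omega|X|^2-2r^2\omega\beta J+r^2\beta^2+2r^2y\beta\eta+C|Y|^2+S\eta^2,\tag{5.8}$$
with
$$C=2p+4\sigma\omega-\nu\omega,\qquad S=\frac\lambda4r^2p\,\omega(2+2\sigma+\nu).$$

As $t\to+\infty$, exponential decay and the flux formula give $\int\mathcal H\,d\theta\to2\pi(N-1)$.

Since $\psi(0)=0$, Taylor expansion shows that $v\to v_0=c_1+c_2e^{-2i\theta}$ as $t\to-\infty$, together with first derivatives. So $\int\mathcal H\,d\theta$ tends to
$$-y(-\infty)\int_0^{2\pi}\big(|v_0'|^2+2\langle iv_0,v_0'\rangle\big)d\theta=-2\pi y(-\infty)(4-4)|c_2|^2=0 .$$
Therefore
$$E-e_1=2\pi(N-1)+\lim_{T\to\infty}\int_{-T}^T\!\int_0^{2\pi}\mathcal Q\,d\theta\,dt .\tag{5.9}$$

### 5.4 Positivity

We construct a function $L$ such that $\mathcal Q+\partial_tL$ is bounded below, pointwise, by a positive multiple of $\eta^2$.

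**Step 1: eliminating $X$ and $B$ for $t<t_*$.** Complete the square in $X$ in (5.8). Since $r^2\omega/\nu=y/h=1-\frac1{2h}$, we get
$$\mathcal Q\ge r^2\Big[\frac{\beta^2}{2h}+\frac yh\,\eta\,(B^2-h^2)\Big]+C|Y|^2+S\eta^2 .\tag{5.10}$$
Define
$$\kappa=\frac{y(b+h)}{\sqrt{2h}},\qquad x_*=\frac{b-h}{\sqrt{2h}}\ge0,$$
$$M(t,\eta)=\max_{x\le x_*}(-2\kappa\eta x-x^2)=\kappa^2\eta^2-(-\kappa\eta-x_*)_+^2 .$$
The function $M$ is nonnegative and $C^1$. The maximum is attained at $\hat x=\min(-\kappa\eta,x_*)$.

By Lemma 10, the number $x=(|B|-h)/\sqrt{2h}$ is at most $x_*$. The bracket in (5.10) is at least
$$x^2+2\kappa\eta x\,\frac{|B|+h}{b+h}.$$
This is nonnegative if $\eta x\ge0$, and at least $x^2+2\kappa\eta x$ otherwise. Hence
$$\mathcal Q\ge-r^2M+C|Y|^2+S\eta^2 .\tag{5.11}$$

Lemma 9(3) gives $\nu\omega\le py/h$, and Lemma 9(4) gives $\sigma\omega\ge gy$. So
$$C\ge C_1+\frac p{2h},\qquad C_1:=p+4gy\ge\min(1,4y).\tag{5.12}$$
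By Lemma 9(2),
$$\frac{1+\sigma}{\gamma^2}\ge1+\sigma+2a\ge1+\sigma+\frac{2(1-\sigma)}\lambda\ge\min\Big(2,1+\frac2\lambda\Big).$$
Setting $W=r^2p\gamma y$, we conclude that
$$S\ge W\min\Big(\lambda,1+\frac\lambda2\Big).\tag{5.13}$$

**Step 2: a nonlinear Hardy inequality.** Let $L_1=\frac12r^2M(t,\eta)$ for $t<t_*$, and $L_1=0$ for $t\ge t_*$. This function is continuous because $\kappa(t_*)=0$.

For $t<t_*$ we have $\frac12<h\le b$. So $x_*$ and $(b+h)/\sqrt{2h}$ increase with $t$, and the latter is at most $1+d$. Thus $\kappa\le(1+d)y$ and $\dot\kappa\ge-(1+d)p\gamma$.

Moreover, $M$ is nondecreasing in $x_*$, and
$$\partial_\kappa M=-2\eta\hat x\in[0,2\kappa\eta^2],\qquad\partial_\eta M=-2\kappa\hat x .$$
It follows that
$$\partial_tL_1\ge r^2M-(1+d)^2W\eta^2-2r^2\kappa|\hat x||v||Y| .\tag{5.14}$$

We always have $|\hat x|\le\kappa|\eta|$, and $0\le\hat x\le x_*$ when $\eta<0$. Hence
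$$\hat x^2|v|^2=\hat x^2(1-\eta)\le(\kappa^2+\kappa x_*)\eta^2 .$$
Put $\Lambda=\dfrac{b+h}{2h}=\dfrac{1+d+y}{1+2y}$. Since $y\le d$,
$$\kappa^2=2hy^2\Lambda^2,\qquad\kappa^2+\kappa x_*=y\Lambda(d+dy+y^2)\le2hy\Lambda d .$$
Young's inequality, Lemma 9(3) and (5.12) now give
$$\begin{aligned}2r^2\kappa|\hat x||v||Y|&\le C_1|Y|^2+\frac{4r^4h^2y^3\Lambda^3d}{C_1}\,\eta^2\\&\le C_1|Y|^2+W\,d\,y\Lambda^3\max(1,4y)\,\eta^2 .\end{aligned}\tag{5.15}$$

We claim that
$$d\,y\Lambda^3\max(1,4y)\le\Phi(d)\qquad\text{for }0<y\le d.\tag{5.16}$$
The function $y\Lambda^3$ increases on $(0,\frac14]$. The derivative of $y^2\Lambda^3$ has the sign of $4y^2+(3-2d)y+2(1+d)$, whose discriminant $4d^2-44d-23$ is negative for $0\le d\le11$. For such $d$, the left side of (5.16) is therefore largest at $y=d$, where $\Lambda=1$. For $d>11$, use $y\Lambda\le d$ and $\Lambda\le1+d$. This proves (5.16).

Combining (5.11)–(5.16), we obtain for $t<t_*$
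$$\mathcal Q+\partial_tL_1\ge\frac p{2h}|Y|^2+W\Big[\min\Big(\lambda,1+\frac\lambda2\Big)-(1+d)^2-\Phi(d)\Big]\eta^2 .\tag{5.17}$$
If $\lambda\ge2$, the bracket is the positive number $\varepsilon$ of Lemma 11.

**Step 3: the region $t>t_*$.** Here $0<k<p/2$ and $p^2/4-y^2=k(p-k)$. Completing the squares in $X$ and $\beta$ in (5.7) gives
$$\begin{aligned}\mathcal Q&\ge\frac{p^2-4y^2}p|Y|^2+r^2\Big(\frac\lambda4p^2-y^2\Big)\eta^2\\&\ge2k|Y|^2+r^2\Big(\frac{\lambda-1}4p^2+k(p-k)\Big)\eta^2 .\end{aligned}\tag{5.18}$$
For $\lambda\ge2$ we therefore take $L=L_1$.

**Step 4: the range $1<\lambda<2$.** Here we move some of the positivity in (5.18) into the core. Take $L=L_1+\ell\eta^2$, where
$$\ell=\begin{cases}r^2p(y+p)/8,&t\le t_*,\\r^2k^2/2,&t\ge t_*.\end{cases}$$
The two formulas agree at $t_*$. Since $|v|^2\le1/p$, for every $c>0$ we have
$$c|Y|^2+\partial_t(\ell\eta^2)\ge\Big(\dot\ell-\frac{4\ell^2}{cp}\Big)\eta^2 .\tag{5.19}$$

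For $t>t_*$, take $c=2k$. Since $h\le\frac12$, we have $k\le hp$. Also $k\le p/2$ and $r^2h\le2a$. Hence
$$\dot\ell-\frac{4\ell^2}{cp}=r^2\Big(k^2-kp(\gamma-\sigma)-\frac{r^2k^3}{2p}\Big)\ge r^2\Big(k^2-kp\gamma-\frac{kpa}2\Big)\ge-r^2k(p-k).$$
This loss is absorbed by (5.18).

For $t<t_*$, take $c=p/(2h)$. Then
$$\dot\ell-\frac{4\ell^2}{cp}=\frac{r^2}8\Big[2(1+\sigma)py+(2+4\sigma-\gamma)p^2-r^2h(y+p)^2\Big].$$
Since $\lambda<2$, Lemma 9(2) gives
$$1+\sigma\ge2\gamma,\qquad \frac yh\le1-\frac1\lambda\le\min\Big(\frac12,\lambda-1\Big).$$
By Lemma 9(1) and (3),
$$r^2h(y+p)^2\le2ap^2+\frac{p\gamma^2}h(2yp+y^2)\le(2a+\gamma)p^2+(\lambda-1)\gamma py .$$
Since $2a+\gamma=2-\gamma$, it follows that
$$\dot\ell-\frac{4\ell^2}{cp}\ge\frac{5-\lambda}8\,W .$$
Finally, $\lambda+\frac{5-\lambda}8\ge1+\frac\lambda2$. So adding (5.19) to (5.17) raises the bracket to at least $\varepsilon$.

**Proof of Proposition 8.** For every $\lambda>1$ we have now shown that
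$$\mathcal Q+\partial_tL\ge\begin{cases}\varepsilon\,r^2p\gamma y\,\eta^2,&t<t_*,\\[2pt]\frac{\lambda-1}4r^2p^2\eta^2,&t>t_*.\end{cases}$$
The function $L$ is continuous and piecewise $C^1$. It tends to zero uniformly at both ends of the cylinder, because $\eta$ is bounded and $k$ decays exponentially. Hence (5.9) holds with $\mathcal Q+\partial_tL$ in place of $\mathcal Q$. Since $E\le e_1$, we conclude that $N=1$ and $\eta\equiv0$.

With $\eta=0$, (5.7) and (5.10) give $\mathcal Q\ge r^2\beta^2/\max(1,2h)$. So $\beta\equiv0$ by (5.9). Thus $|\psi|=f$ and $B=h$, and by (1.1) the currents of $\psi$ and $\psi_0$ agree. After a gauge change we have $A=A_0$, and then $v$ is a constant of modulus one. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** By conjugation we may assume that the degree $N$ is positive. The case $\lambda=1$ of (a) is the theorem of Bogomolny and Taubes. For $\lambda\ne1$, let $N_1,\dots,N_s$ be the degrees of the solutions given by Lemma 3.

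If $\lambda>1$, Proposition 8 shows that each of these solutions has energy at least $e_1$. Hence $m_N\ge e_1$.

If $\lambda<1$, put $n=\sum_i|N_i|\ge N$. Proposition 7 and Lemma 6 give
$$m_N\ge\sum_ie_{|N_i|}\ge\sum_i\frac{|N_i|}n\,e_n=e_n\ge e_N .$$
Moreover, $e_N>e_1$ when $N\ge2$. This proves the inequalities in (a) and (b).

A configuration attaining equality is a minimizer in its degree. Compactly supported variations preserve the degree, so it is a weak solution of (1.1), and is smooth after a gauge change. Proposition 7 or Proposition 8 identifies it with the vortex. The monotonicity of $e_n/n$ is part of Lemma 6. ∎

**Proof of Corollary 2.** For almost every $z\in\mathbb R^{n-2}$, a compactly supported perturbation of the sheet restricts on $\mathbb R^2\times\{z\}$ to a configuration of degree $N$. Its planar energy is at least $e_{|N|}$, by Theorem 1, or by [Bo] when $\lambda=1$. The remaining terms of the energy density are nonnegative, and they vanish for the sheet. Integrate over a bounded set of $z$ containing the projection of the support of the perturbation. ∎
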